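\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{times}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}
\title{Absence of superdiffusion in band matrices without time-reversal symmetry via a renewal method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider complex Hermitian block band matrices with Lorentzian blocks in dimension $d$, and their unitary counterparts. We prove that the mean square displacement at time $t$ is $\mathrm{O}(t^{1+\varepsilon})$ if $d\geq4$, and $\mathrm{O}(t^{4/3+\varepsilon})$ if $d=3$. In the Hermitian case this is an estimate on the resolvent, with $t=1/\operatorname{Im}z$. The bounds hold for all times, uniformly in the volume and the block size. No small parameter is involved. The proof writes averaged transition probabilities as sums of positive weights, which have the renewal structure of self-avoiding walks.
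\end{abstract}

\section{Introduction}
A random band matrix $H$ describes a quantum particle hopping on a $d$-dimensional lattice with random amplitudes. Its motion up to time $t$ is encoded in the resolvent $G(z)=(H-z)^{-1}$ at $\operatorname{Im}z=1/t$. The conjecture of \emph{quantum diffusion} compares $|G_{xy}|^{2}$ with the resolvent of a random walk. For the Anderson model, a form of it is Problem 3 in Simon's list \cite{Sim00}. At the level of the mean square displacement, and for $d\geq3$, the expected picture has two halves.
\begin{itemize}
\item If the band is wide enough, the particle spreads at least diffusively.
\item Whatever the band width and the energy, the particle spreads at most diffusively.
\end{itemize}
This paper concerns the second half, for complex Hermitian matrices.

Both halves are well understood on time scales that are limited in terms of a large band width. The first results were obtained in \cite{EK11,EKYY13}. Dubova and Yang \cite{DY24} brought the flow method of \cite{vSW19} to this problem, and proved quantum diffusion for one-dimensional $N\times N$ matrices with band width much larger than $N^{8/11}$. Yau and Yin \cite{YY25} and Erd\H{o}s and Riabov \cite{ER25} then reached the exponent $1/2$, which is optimal by work of Drogin \cite{Dro25}. Higher dimensions were treated in \cite{DYYY25a,DYYY25b}, and exponentially large scales in $d=2$ in \cite{LY26}.

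Unlimited times have been approached only recently, and for real symmetric operators. The preprint \cite{OAI26a} reports absolutely continuous spectrum for the weakly disordered Anderson model in $d\geq3$; see also \cite{YY26}. Building on it, Gao \cite{Gao26} proposes a proof of quantum diffusion at fixed weak disorder. The work closest to ours is \cite{OAI26b}, on the planar Anderson model, since it needs no small parameter. It attaches absorbing ports to the system and removes them one at a time with Cauchy distributed couplings. Each removal lowers the mean Dirichlet energy of the squared scattering amplitudes by a square. This is a mechanism that prevents the conductivity from growing with the scale.

That mechanism relies on time-reversal symmetry. For a complex Hermitian matrix, $|G_{xy}|\neq|G_{yx}|$ in general, and the square becomes a product of an incoming and an outgoing drift, which has no sign. The difficulty is not artificial. Complex hopping can create chiral channels that do not backscatter \cite{CC88}, and even a classical particle can be made superdiffusive by an incompressible random drift \cite{CHT22}. We are not aware of an earlier bound near the diffusive exponent, valid at every band width, in this symmetry class.

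We prove such a bound in all dimensions $d\geq4$, and the exponent $4/3$ in $d=3$. Our matrices have Lorentzian (matrix Cauchy) blocks, in the tradition of \cite{Llo69,Bro95}. The result falls short of the full conjecture: it loses a factor $t^{\varepsilon}$, the exponent in $d=3$ is not expected to be sharp, and Gaussian entries are not covered. Section \ref{section:refine} discusses these points.

The proof borrows from the theory of self-avoiding walks. We expand the resolvent in scattering paths and group together paths that use each link equally often, as is done for quantum graphs in \cite{SS00}. Different groups are orthogonal, so each carries a non-negative weight, and the weights of disjoint groups multiply. This lets us use bridges and their irreducible factors, in the sense of Hammersley and Welsh \cite{HW62} and Kesten \cite{Kes63}. If transport were superdiffusive, bridges would be so thin that two of them miss each other, as random walks do above four dimensions \cite{Law91}. Joining two disjoint bridges by a U-turn would then produce more reflected flux than unitarity allows. Refuting fast motion by surgery at renewal points is an idea of Duminil-Copin and Hammond \cite{DH13}. Here conservation of flux supplies the estimates that make the surgery quantitative.

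\section{Main results}
Fix $d\geq3$, and let $L\geq3$ and $W\geq1$ be integers. We identify each edge of the torus $(\Z/L\Z)^{d}$, or of $\Z^{d}$, with its midpoint, and we write $|\cdot|$ for the (periodic) supremum distance. Each edge carries a copy of $\C^{W}$, so our matrices have dimension $N=dWL^{d}$.

Let $U_{x}$, indexed by the vertices $x$, be independent Haar unitary matrices of size $2dW$. Set
\begin{align*}
H:=\sum_{x}H_{x},\qquad H_{x}:=i(U_{x}+1)(U_{x}-1)^{-1},
\end{align*}
where $H_{x}$ acts on the coordinates of the $2d$ edges at $x$. The matrix $H_{x}$ has the unitarily invariant density proportional to $\det(1+H_{x}^{2})^{-2dW}$; this is the Lorentzian analogue of the GUE. Thus $H$ is a complex Hermitian band matrix whose $W\times W$ block $H_{ef}$ vanishes unless the edges $e,f$ share a vertex.

Throughout, $z=E+i\eta$ with $\eta>0$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $d$. We also set
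\begin{align*}
\theta_{3}:=\tfrac13,\qquad\theta_{d}:=0\quad\text{for }d\geq4.
\end{align*}

\subsection{The resolvent profile}
As in \cite{EKYY13,DY24}, we study a local average of the squared resolvent entries, namely
\begin{align*}
T_{ef}(z):=W^{-1}\|G(z)_{fe}\|_{\HS}^{2},\qquad G(z):=(H-z)^{-1}.
\end{align*}

\begin{theorem}\label{theorem:main}
For every $\varepsilon>0$ there is $C=C(d,\varepsilon)$ such that, for all $L$, $W$, $z$ and every edge $e$,
\begin{align}
\eta^{2}\sum_{f}|e-f|^{2}\,\E T_{ef}(z)\leq C\left(\frac{|z+2i|^{2}}{\eta}\right)^{\theta_{d}+\varepsilon}.\label{eq:main}
\end{align}
\end{theorem}

The left side of \eqref{eq:main} is, up to a constant, the Kubo conductivity per orbital at resolution $\eta$. Dividing it by $\eta$ gives the mean square displacement at energy $E$ and time $1/\eta$. The left side would be of order $1$ if $T$ were the diffusion profile, and of order $\eta^{-1}$ for ballistic motion. So for bounded $z$ and $d\geq4$, the theorem gives the diffusive bound up to a factor $\eta^{-\varepsilon}$. There is no relation among $L$, $W$ and $\eta$. In particular, the bound holds at fixed $W$ and at any mobility edge.

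\subsection{The unitary evolution}
The same proof gives a bound at fixed times for unitary band matrices. Place a copy of $\C^{W}$ on each \emph{oriented} edge of $\Z^{d}$. Let $\mathcal{U}$ be the unitary operator which, for each $x$, applies $U_{x}$ to the amplitudes on the edges pointing to $x$ and puts the result on the edges pointing away from $x$. This is a quantum walk with static disorder, of the type introduced in \cite{CC88}.

\begin{theorem}\label{theorem:unitary}
For every $\varepsilon>0$ there is $C=C(d,\varepsilon)$ such that, for all $W,n\geq1$ and every oriented edge $e$,
\begin{align*}
W^{-1}\sum_{f}|e-f|^{2}\,\E\|(\mathcal{U}^{n})_{fe}\|_{\HS}^{2}\leq Cn^{1+\theta_{d}+\varepsilon}.
\end{align*}
\end{theorem}

\subsection{Outline for the rest of the paper}
In Section \ref{section:network} we construct the positive weights and deduce both theorems from a bound on bridges, Proposition \ref{prop:key}. That bound is proved in Section \ref{section:key}. Section \ref{section:refine} describes what remains open. Appendix \ref{section:aux} contains four estimates on bridges, which depend only on Lemmas \ref{lemma:algebra}, \ref{lemma:flux} and \ref{lemma:renewal}.

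\section{The network expansion}\label{section:network}
Both models are instances of the following \emph{network}, on $\Z^{d}$ or on the torus. Its \emph{nodes} are the vertices and the edges. If the vertex $x$ lies on the edge $e$, there are two directed \emph{links} $x\to e$ and $e\to x$. Each edge also has a fixed number of \emph{bath links} arriving from outside the network, and the same number leaving it. Every link carries $\C^{W}$.

Each node maps its incoming amplitudes to its outgoing amplitudes by a unitary matrix. At a vertex $x$ this matrix is $U_{x}$. At every edge it is $S\otimes\mathrm{Id}_{W}$ for one deterministic unitary $S$. We assume that the block of $S$ between non-bath links is
\begin{align*}
\begin{pmatrix}r&\tau\\ \tau&r\end{pmatrix},\qquad\text{and we set}\quad\lambda:=1-|r|^{2}-|\tau|^{2}\in[0,1].
\end{align*}
So a wave arriving at an edge is reflected with amplitude $r$ and transmitted with amplitude $\tau$, and a fraction $\lambda$ of it is lost to the bath.

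\begin{defn}
A \emph{path} is a finite sequence of links, each beginning at the node where the previous one ends. It \emph{visits} the nodes at which consecutive links meet. Its amplitude is the ordered product of the corresponding $W\times W$ blocks of the node matrices (the identity, if there is only one link).

A \emph{diagram} $\gamma$ is the class of all paths with a given first link, a given last link, and a given number of uses of each link. These paths visit the same set of nodes $V(\gamma)$. We let $A(\gamma)$ be the sum of their amplitudes, and we define the \emph{weight}
\begin{align*}
w(\gamma):=W^{-1}\E\|A(\gamma)\|_{\HS}^{2}.
\end{align*}
The weight of a set of diagrams is the sum of their weights.
\end{defn}

\begin{lemma}\label{lemma:algebra}
\emph{(a)} If $\gamma\neq\gamma'$ have the same first link and the same last link, then $\E\operatorname{Tr}A(\gamma)^{*}A(\gamma')=0$.

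\emph{(b)} Let $V(\gamma_{1}),V(\gamma_{2})$ be non-empty and disjoint. Suppose that the last link of $\gamma_{1}$ is the first link of $\gamma_{2}$, and that it ends at a vertex. Then joining the paths of $\gamma_{1}$ and $\gamma_{2}$ along this link gives exactly the paths of one diagram $\gamma_{1}\gamma_{2}$, and $w(\gamma_{1}\gamma_{2})=w(\gamma_{1})w(\gamma_{2})$.
\end{lemma}
\begin{proof}
Every non-bath link labels a block of rows or columns of exactly one $U_{x}$. Multiplying this block by a phase preserves the law of $U_{x}$. Some non-bath link is used a different number of times by $\gamma$ and $\gamma'$, and averaging over its phase gives (a).

For (b), let $c$ be the common link. In the joined diagram, every link other than the first, the last and $c$ has both ends in $V(\gamma_{1})$ or both ends in $V(\gamma_{2})$, and $c$ is used once in between. Hence every path of the joined diagram is a path of $\gamma_{1}$ followed by a path of $\gamma_{2}$, and $A(\gamma_{1}\gamma_{2})=A(\gamma_{2})A(\gamma_{1})$. The two factors are independent. In $A(\gamma_{2})$, the columns labelled by $c$ appear only in the rightmost factor. They can be multiplied by any element of $\mathrm{U}(W)$ without changing the law. Therefore $\E A(\gamma_{2})^{*}A(\gamma_{2})=w(\gamma_{2})\mathrm{Id}$, and the weights multiply.
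\end{proof}

Whenever we write a product of diagrams, it is understood that the factors visit disjoint sets.

\subsection{Conservation of flux}
Let $D$ be a set of nodes. We say that $\gamma$ is \emph{in} $D$ if $V(\gamma)\subset D$. A diagram in $D$ \emph{exits} $D$ if its last link does not end in $D$, and \emph{enters} $D$ if its first link does not begin in $D$.

\begin{lemma}\label{lemma:flux}
Let $D\subset D'$, and consider diagrams whose first link is a fixed link $a$ ending in $D$.
\begin{itemize}
\item[\emph{(a)}] Those that exit $D$ have weight at most $1$.
\item[\emph{(b)}] We have $w\{\gamma\text{ exits }D'\text{ and is not in }D\}\leq w\{\gamma\text{ exits }D\text{ by a link ending in }D'\}$.
\item[\emph{(c)}] If $a$ ends at a vertex, those that exit $D$ and visit at least $j\geq1$ edges have weight at most $(1-\lambda)^{j-1}$.
\end{itemize}
Parts \emph{(a)} and \emph{(b)} also hold in reversed form. That is, we may fix a last link beginning in $D$, and replace ``exits'' and ``ending'' by ``enters'' and ``beginning''.
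\end{lemma}
\begin{proof}
Let $\mathcal{A}$ be any family of non-empty finite sets of nodes. Let $V^{+}(\gamma)$ be $V(\gamma)$ together with the node where the last link ends. If the last link goes to the bath, we declare that $V^{+}(\gamma)\notin\mathcal{A}$.

Sum the amplitudes of the $n$-link diagrams with $V^{+}\in\mathcal{A}$, regarding the result as a function of the last link. Applying the node matrices to it gives the corresponding sum over the $(n+1)$-link diagrams with $V\in\mathcal{A}$. This step is an isometry, so by Lemma \ref{lemma:algebra}(a) the two sets of diagrams have the same weight. The one-link diagram has $V=\emptyset$. Hence, among diagrams with at most $n$ links, $w\{V\in\mathcal{A}\}\leq w\{V^{+}\in\mathcal{A}\}<\infty$. Cancelling the common part and letting $n\to\infty$, we get
\begin{align}
w\{V\in\mathcal{A},\ V^{+}\notin\mathcal{A}\}\leq w\{V\notin\mathcal{A},\ V^{+}\in\mathcal{A}\}.\label{eq:balance}
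\end{align}
For (a), let $\mathcal{A}$ consist of the non-empty subsets of $D$. Only the one-link diagram contributes to the right side. For (b), let $\mathcal{A}$ consist of the subsets of $D'$ that are not contained in $D$.

For (c), let $\mathcal{A}$ consist of the subsets of $D$ with exactly $j$ edges, and let $p_{j}$ be the right side of \eqref{eq:balance}. Let $q_{j}$ be the weight of the diagrams that exit $D$ and visit exactly $j$ edges. Then $p_{1}\leq1$ by (a), and \eqref{eq:balance} reads $p_{j+1}+q_{j}\leq p_{j}$. A diagram counted by $p_{j}$ ends at an edge that it has not visited, and we may extend it into the bath there. This shows $q_{j}\geq\lambda p_{j}$. Thus $\sum_{i\geq j}q_{i}\leq p_{j}\leq(1-\lambda)^{j-1}$.

The reversed statements follow by reversing all links and transposing all node matrices.
\end{proof}

\subsection{Bridges}
In this subsection we work on $\Z^{d}$. A \emph{root} is a vector $\pm\mathbf{e}_{i}\pm\mathbf{e}_{j}$ with $i\neq j$, where $\mathbf{e}_{i}$ are the coordinate vectors. We write $\alpha\sim\beta$ if $\alpha\cdot\beta=1$. In that case $\beta-\alpha$ is a root and $\beta-\alpha\sim\beta$.

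Signed permutations of the coordinates preserve the weights of diagrams without bath links. They act transitively on the roots, and those fixing $\beta$ act transitively on the $4(d-2)$ roots $\alpha\sim\beta$. The last fact is our reason for using these directions; see Lemma \ref{lemma:turn}. One signed permutation fixing $\beta$ is
\begin{align}
\sigma_{\beta}x:=(\beta\cdot x)\beta-x.\label{eq:sigma}
\end{align}
We call $\alpha\cdot x$ the \emph{$\alpha$-level} of a node $x$. Vertices have integer levels, and a link changes the level by $0$ or $\pm\frac12$.

\begin{defn}
An \emph{$\alpha$-piece} is a diagram in $\{\alpha\cdot x\geq0\}$ whose first link comes to the origin from an edge of $\alpha$-level $-\frac12$, and whose last link ends at a vertex $y(\gamma)$. It is an \emph{$\alpha$-bridge of height $h\geq1$} if it is in $\{0\leq\alpha\cdot x<h\}$ and $\alpha\cdot y(\gamma)=h$.
\end{defn}

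There are two possible first links. Neither is used again, so exchanging two column blocks of $U_{0}$ shows that the choice does not affect the weight. \emph{We identify the two choices, and count each piece once.} We may therefore attach a translate of an $\alpha$-piece to any diagram whose last link raises the $\alpha$-level and ends at a vertex, provided the visited sets are disjoint.

Let $b(h)$ be the weight of the $\alpha$-bridges of height $h$, which does not depend on $\alpha$. Set
\begin{align*}
b(0):=1,\qquad B(R):=\sum_{0\leq h<R}b(h).
\end{align*}
A bridge is \emph{irreducible} if it is not a product of two bridges in the same direction. We write $\sum_{\mathrm{irr}}$ for a sum over the irreducible $\alpha$-bridges.

\begin{lemma}\label{lemma:renewal}
The sequence $b$ is non-increasing, and $b(h)\leq(1-\lambda)^{h-1}$ for $h\geq1$. We have $\sum_{\mathrm{irr}}w\leq1$. For an integer $R\geq1$ and $k\in\mathbb{R}^{d}$, set $\phi_{R}(k):=\sum_{\mathrm{irr}}w\,e^{-h/R}e^{ik\cdot y}$. Then
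\begin{align}
1+\sum_{\alpha\text{-}\mathrm{bridges}}w\,e^{-h/R}e^{ik\cdot y}=\frac{1}{1-\phi_{R}(k)},\qquad\frac{1}{1-\phi_{R}(0)}\leq2B(R).\label{eq:renewal}
\end{align}
\end{lemma}
\begin{proof}
The first sentence follows from Lemma \ref{lemma:flux} applied to slabs, since a bridge of height $h$ visits at least $h$ edges. A bridge splits at level $j$ exactly when it passes only once between the levels $j-\frac12$ and $j$. So it has a unique factorization into irreducible bridges, and any sequence of irreducible bridges can be multiplied. Lemma \ref{lemma:algebra}(b) turns the left side of the identity into a geometric series. At $k=0$ its sum is $\sum_{h}b(h)e^{-h/R}\leq B(R)\sum_{j\geq0}e^{-j}\leq2B(R)$. Thus $\phi_{R}(0)<1$, which gives \eqref{eq:renewal}. Letting $R\to\infty$ gives $\sum_{\mathrm{irr}}w\leq1$.
\end{proof}

The following is our main estimate. We prove it in Section \ref{section:key}.

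\begin{prop}\label{prop:key}
Let $\Lambda:=1$ if $d\geq4$, and $\Lambda:=\min(\ell^{1/2},\lambda^{-1/3})$ if $d=3$. For every $\varepsilon>0$ there is $C=C(d,\varepsilon)$ such that $B(\ell)\leq C\ell^{\varepsilon}\Lambda$ for all $\ell\geq1$, all $W$ and all $S$.
\end{prop}

The number $b(h)$ is the mean transmission probability of a slab of thickness $h$, and $b(h)\leq B(h)/h$. For $d\geq4$ the proposition therefore gives $b(h)\leq Ch^{-1+\varepsilon}$ even without absorption. This is the upper bound in Ohm's law, up to $h^{\varepsilon}$.

\subsection{Proof of Theorems \ref{theorem:main} and \ref{theorem:unitary}}
\begin{lemma}\label{lemma:radius}
Let $\lambda>0$. On $\Z^{d}$ or on the torus, fix a bath link $a$ arriving at an edge $e$. Let $\rad(\gamma)$ be the largest distance from $e$ to a node of $V(\gamma)$. Summing over the diagrams that begin with $a$ and end in the bath, we have
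\begin{align*}
\sum_{\gamma}w(\gamma)\rad(\gamma)^{2}\leq C(d,\varepsilon)\lambda^{-\theta_{d}-\varepsilon}.
\end{align*}
\end{lemma}
\begin{proof}
We may assume that the origin is an endpoint of $e$. For a root $\alpha$ and $h\geq1$, let $F_{\alpha}(h)\leq1$ be the weight of the diagrams on $\Z^{d}$ that begin with $a$, are in $\{\alpha\cdot x<h\}$, and end at a vertex of $\alpha$-level $h$.

The set $D=\{x:\alpha\cdot x<h\text{ for all roots }\alpha\}$ lies in $\{|x|<h\}$. If $h\leq L/4$, it embeds in the torus together with the nodes adjacent to it. A diagram with $\rad\geq2h$ is not in $D$. So Lemma \ref{lemma:flux}(b), with $D'$ the set of all nodes, gives
\begin{align*}
w\{\gamma\text{ ends in the bath},\ \rad(\gamma)\geq2h\}\leq\sum_{\alpha}F_{\alpha}(h).
\end{align*}
On the torus this also holds for $h>L/4$, since the left side is then zero.

Now take the diagrams counted by $F_{\alpha}(h')$ for some $h'>h$, and translate them to end at the origin. The results are distinct. They enter $\{\alpha\cdot x<0\}$ from the bath, and they are not in the slab $\{-h\leq\alpha\cdot x<0\}$. By the reversed Lemma \ref{lemma:flux}(b), their weight is at most that of the diagrams which enter this slab from below and end at the origin. These are translates of bridges, with either first link. Hence $\sum_{h'>h}F_{\alpha}(h')\leq2b(h)$.

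Summing over $h$, and using Lemma \ref{lemma:flux}(a) for small radii, we obtain $\sum w\rad^{2}\lesssim\sum_{h\geq0}b(h)$. By Lemma \ref{lemma:renewal}, this is $\lesssim B(\lambda^{-2})$. Proposition \ref{prop:key} with $\ell=\lambda^{-2}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Give each edge one incoming and one outgoing bath link, and take
\begin{align*}
S=\mathrm{Id}-\frac{2i}{z+2i}vv^{\top},\qquad v=(1,1,\sqrt{\eta})^{\top}.
\end{align*}
This matrix is unitary, and $r=z/(z+2i)$, $\tau=-2i/(z+2i)$ and $\lambda=4\eta/|z+2i|^{2}$.

Consider amplitudes satisfying the relations at all nodes, with bath input $s$ and bath output $s'$. Let $\psi_{e}$ be $(z+2i)^{-1}v^{\top}$ applied to the three inputs of $e$. The relation at $e$ says that the amplitude on $x\to e$ minus the amplitude on $e\to x$ is $2i\psi_{e}$, and that $s'_{e}=s_{e}-2i\sqrt{\eta}\psi_{e}$. Since $U_{x}=(H_{x}+i)(H_{x}-i)^{-1}$, the relation at $x$ then says that the amplitudes leaving $x$ are $(H_{x}+i)\psi$, restricted to the edges at $x$. Inserting this in the definition of $\psi$ gives $(H-z)\psi=-\sqrt{\eta}s$. So the finite linear system has a unique solution, and $s'=(1+2i\eta G(z))s$.

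If we replace every $U_{x}$ by $\xi U_{x}$ with $0<\xi<1$, the solution is given by its convergent expansion in paths. Let $\xi\uparrow1$. By Fatou's lemma and Lemma \ref{lemma:algebra}(a), for $f\neq e$ the number $4\eta^{2}\E T_{ef}(z)$ is at most the weight of the diagrams from the bath at $e$ to the bath at $f$. These diagrams have $\rad\geq|e-f|$, so Lemma \ref{lemma:radius} gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:unitary}]
Take $\lambda=1/(2n)$, $r=0$ and $\tau=\sqrt{1-\lambda}$. Let $S$ consist of two $2\times2$ rotations, each coupling one direction of travel to its own pair of bath links. Let $a$ be the bath link feeding the oriented edge $e$.

A diagram from $a$ to the bath with $m\geq1$ passages through vertices has weight $\lambda^{2}(1-\lambda)^{m-1}w_{0}(\gamma)$, where $w_{0}(\gamma)$ is the weight of the corresponding group of terms in $\mathcal{U}^{m}$. Let $\varrho_{m}$ be the sum of $w_{0}\rad^{2}$ over these diagrams. By Lemma \ref{lemma:algebra}(a), the left side of the theorem is at most $\varrho_{n}$.

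For each $m$, the weights $w_{0}$ sum to $1$. For $h>0$, those with $\rad<h$ sum to $W^{-1}\sum_{f}\E\|((P\mathcal{U})^{m})_{fe}\|_{\HS}^{2}$, where $P$ projects onto the oriented edges whose tail and midpoint are at distance less than $h$ from $e$. This quantity is non-increasing in $m$, so $\varrho_{m}$ is non-decreasing. Therefore
\begin{align*}
\lambda\varrho_{n}\lesssim\sum_{m\geq n}\lambda^{2}(1-\lambda)^{m-1}\varrho_{m}\leq C\lambda^{-\theta_{d}-\varepsilon}
\end{align*}
by Lemma \ref{lemma:radius}, which is the claim.
\end{proof}

\section{Bounds on the bridge sum \texorpdfstring{$B(\ell)$}{B}}\label{section:key}
We prove Proposition \ref{prop:key} by contradiction. Suppose that, for some $\varepsilon>0$, there is a sequence of networks and of scales $\ell$ along which $B(\ell)/(\ell^{\varepsilon}\Lambda)\to\infty$. Since $B(\ell)\leq\ell+1$, we have $\ell\to\infty$. All statements in this section are meant for late terms of a subsequence. We write $X\prec Y$, or $Y\succ X$, if for every $\delta>0$ we eventually have $X\leq\ell^{\delta}Y$.

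We first select three nearby scales $R_{1}\ll R_{2}\ll R_{3}$ between which $B$ grows. At scale $R_{1}$, we show that bridges move sideways. At scale $R_{2}$, this gives a bridge whose endpoint is spread out. We then use that bridge in a U-turn joining two bridges of scale $R_{3}$.

\subsection{Choice of scales}
\begin{lemma}\label{lemma:scales}
There are a fixed $\kappa>0$ and integers $\ell^{\kappa}\leq R_{1}<R_{2}<R_{3}\leq\ell$ such that
\begin{align}
&B(R_{i+1})\geq\ell^{2\kappa}B(R_{i}),\quad R_{i+1}\geq\ell^{\kappa}R_{i}&&\text{for }i=1,2,\label{eq:growth}\\
&R_{i}\,b(CR_{i})\succ B(R_{i})&&\text{for }i=1,2,3\text{ and each fixed integer }C\geq1,\label{eq:regular}\\
&R_{3}\leq\ell^{\varepsilon/10}R_{1},\quad B(R_{3})\geq\ell^{\varepsilon/2}\Lambda.\label{eq:large}
\end{align}
\end{lemma}
\begin{proof}
Since $b$ is non-increasing, $B(CR)\leq\lceil C\rceil B(R)$ for $C,R\geq1$. Hence, along a subsequence, $\log B(\ell^{x})/\log\ell$ converges uniformly on $[0,1]$ to a non-decreasing Lipschitz function $F$ with $F(0)=0$. We may also assume that $\log\Lambda/\log\ell\to\theta$. Then $F(1)\geq\theta+\varepsilon$.

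The set of $x\in(0,1)$ with $F(x)>\theta+\varepsilon/2$ and $F'(x)>0$ therefore has positive measure. Choose $x_{1}<x_{2}<x_{3}$ in it with $x_{3}-x_{1}<\varepsilon/10$, and let $R_{i}=\lceil\ell^{x_{i}}\rceil$. We have $F(x)>F(x_{i})$ for all $x>x_{i}$. This gives \eqref{eq:growth} for small $\kappa$, and \eqref{eq:large} holds by construction. For any fixed $x\in(x_{i},1]$ we also get, eventually,
\begin{align*}
B(R_{i})\leq B(\ell^{x})-B(CR_{i})\leq\ell^{x}b(CR_{i}).
\end{align*}
Taking $x$ close to $x_{i}$ proves \eqref{eq:regular}.
\end{proof}

\subsection{Random pieces}
We say that a random piece $\Gamma$ has \emph{mass} $m$ if $\pp(\Gamma=\gamma)\leq w(\gamma)/m$ for all $\gamma$. We use two kinds of random pieces.

Let $A_{0}:=16d^{2}$. A \emph{standard $\alpha$-bridge} of height $h$ is sampled, in proportion to $w$, from the $\alpha$-bridges of height $h$ in $\{|x|<A_{0}h\}$. Its law is invariant under $\sigma_{\alpha}$. By Lemma \ref{lemma:confine}, it has mass $b(h)/2$.

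To change direction, we use the following pyramids, where $u\geq1$ is an integer:
\begin{align*}
\Pi^{+}_{\beta}(u)&:=\{x:\beta\cdot x\geq0,\ \text{and }\alpha\cdot x<u\text{ for all }\alpha\sim\beta\},\\
\Pi^{-}_{\beta}(u)&:=\{x:\beta\cdot x<0,\ \text{and }\alpha\cdot x\geq-u\text{ for all }\alpha\sim\beta\}.
\end{align*}
Both lie in $\{|x|\leq u\}$. For example, if $\beta=\mathbf{e}_{1}+\mathbf{e}_{2}$, the first is given by $x_{1}+x_{2}\geq0$ and $\max(x_{1},x_{2})+|x_{j}|<u$ for all $j\geq3$. Writing $\beta=\alpha+(\beta-\alpha)$, we also see that
\begin{align}
-u\leq\alpha\cdot x<u\quad\text{and}\quad-2u\leq\beta\cdot x<2u\qquad\text{for }x\in\Pi^{\pm}_{\beta}(u),\ \alpha\sim\beta.\label{eq:pyramid}
\end{align}
Let $\alpha\sim\beta$. A \emph{turn from $\beta$ to $\alpha$ of size $u$} is a $\beta$-piece in $\Pi^{+}_{\beta}(u)$ with $\alpha\cdot y=u$. Its last link raises the $\alpha$-level. A \emph{reverse turn from $\alpha$ to $\beta$ of size $u$} is an $\alpha$-piece with $\alpha\cdot y=u$ that is in $y+\Pi^{-}_{\beta}(u)$. Its last link raises the $\beta$-level. By Lemma \ref{lemma:turn}, each of these two families has weight at least $b(2u+1)/(4d)$. We sample from them in proportion to $w$.

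The height or size of a piece is determined by the piece. Thus \eqref{eq:regular} has the following consequence:
\begin{equation}
\parbox{0.85\textwidth}{A standard bridge, turn or reverse turn has mass $\succ B(R_{i})$ if its height or size is uniform on $R_{i}$ consecutive positive integers of order $R_{i}$.}\label{eq:mass}
\end{equation}

A product of pieces may have many factorizations, so we must control overcounting. Fix $K:=100A_{0}$, and let $R$ be $R_{1}$ or $R_{2}$. A diagram is \emph{$R$-crowded} if it can be written as $\gamma_{1}\gamma_{2}\gamma_{3}$, where $\gamma_{2}$ is a translate of a bridge of height at most $K^{4}R$ with at least $B(R)\log^{2}\ell$ irreducible factors.

\begin{lemma}\label{lemma:count}
Let $(\Gamma_{1},\ldots,\Gamma_{p})$, with $p\leq7$, be a random tuple of diagrams that takes each value $(\gamma_{1},\ldots,\gamma_{p})$ with probability at most $m^{-1}\prod_{i}w(\gamma_{i})$, where $m\geq\ell^{-2}$. Let $\mathcal{G}$ be an event on which the product $\Gamma=\Gamma_{1}\cdots\Gamma_{p}$ is defined, begins with a fixed link, is in $\{|x|\leq\ell^{2}\}$, and ends at a node that it has not visited. Suppose that each diagram which is not $R$-crowded arises from at most $M$ tuples in $\mathcal{G}$. Then, uniformly over functions $\varphi$ with values in $[0,2]$,
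\begin{align*}
\sum_{\gamma}w(\gamma)\varphi(\gamma)\geq\frac{m}{M}\Big(\E[\varphi(\Gamma)\mathbf{1}_{\mathcal{G}}]-\mathrm{o}(1)\Big),
\end{align*}
where the sum is over the values that $\Gamma$ takes on $\mathcal{G}$.
\end{lemma}
\begin{proof}
If $\gamma$ is not crowded, Lemma \ref{lemma:algebra}(b) gives $\pp(\mathcal{G},\Gamma=\gamma)\leq Mw(\gamma)/m$. It remains to show that $\pp(\mathcal{G},\Gamma\text{ is crowded})\to0$.

In a factorization $\gamma_{1}\gamma_{2}\gamma_{3}$ there are $\ell^{\mathrm{O}(1)}$ choices for the last links of the three factors. Given these links, the choices of $\gamma_{1}$ have weight at most $1$: apply Lemma \ref{lemma:flux}(a) to the set of all nodes except the one where $\gamma_{1}$ ends. The same holds for $\gamma_{3}$. By Lemma \ref{lemma:cuts}, the choices of $\gamma_{2}$ have weight at most $\ell^{\mathrm{O}(1)}e^{-c\log^{2}\ell}$ for some $c=c(d)>0$. Finally, any diagram arises from only $\ell^{\mathrm{O}(1)}$ tuples, since a tuple is determined by its product and its joining links. So the probability in question is at most $\ell^{\mathrm{O}(1)}e^{-c\log^{2}\ell}$.
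\end{proof}

\subsection{Transverse spreading of bridges}
From now on $\alpha:=\mathbf{e}_{1}+\mathbf{e}_{2}$. The next lemma rules out bridges that run along a straight line. We build $\alpha$-bridges whose middle part is a $\beta$-bridge of random height.

\begin{lemma}\label{lemma:fourier}
Suppose that $k\cdot\alpha=0$, and that $\operatorname{dist}(k\cdot\beta,2\pi\Z)\geq2\pi/R_{1}$ for some $\beta\sim\alpha$. Then, uniformly in $k$,
\begin{align*}
\sum_{\mathrm{irr}}w\,(1-\cos k\cdot y)\succ B(R_{1})^{-1}.
\end{align*}
\end{lemma}
\begin{proof}
Write $R=R_{1}$. Take the following four independent pieces, with heights and sizes uniform on the integers of the stated intervals.
\begin{itemize}
\item $\Gamma_{1}$ is a reverse turn from $\alpha$ to $\beta$ of size $u_{-}\in[K^{2}R,K^{2}R+R)$.
\item $\Gamma_{2}$ is a standard $\beta$-bridge of height $h_{2}\in[KR,KR+R)$. Given $h_{2}$, we condition it on $\alpha\cdot y\geq h_{2}/2$.
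\item $\Gamma_{3}$ is a standard $\beta$-bridge of height $h_{3}\in[R,2R)$.
\item $\Gamma_{4}$ is a turn from $\beta$ to $\alpha$ of size $u_{+}\in[K^{2}R,K^{2}R+R)$.
\end{itemize}
By \eqref{eq:sigma}, $\alpha\cdot y+\alpha\cdot\sigma_{\beta}y=\beta\cdot y$, so the condition on $\Gamma_{2}$ has probability at least $\frac12$. Hence all four pieces have mass $\succ B(R)$, by \eqref{eq:mass}. Placed end to end, they occupy disjoint ranges of $\beta$-levels, so $\Gamma=\Gamma_{1}\Gamma_{2}\Gamma_{3}\Gamma_{4}$ is always defined.

We check that $\Gamma$ is an $\alpha$-bridge. Measure $\alpha$-levels from the start of $\Gamma_{2}$, and let $g$ be the level at which $\Gamma_{4}$ starts. Then $g\geq KR/2-4A_{0}R\geq R\geq|u_{+}-u_{-}|$. The diagram $\Gamma$ starts at level $-u_{-}$ and ends at level $g+u_{+}$. By \eqref{eq:pyramid}, the levels of $\Gamma_{1}$ lie in $[-u_{-},u_{-})$ and those of $\Gamma_{4}$ lie in $[g-u_{+},g+u_{+})$. The levels of $\Gamma_{2}\Gamma_{3}$ are at most $8A_{0}KR<K^{2}R$ in absolute value. All of these lie in $[-u_{-},g+u_{+})$. So $\Gamma$ is an $\alpha$-bridge, of height $\mathrm{O}(R)$.

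Next we bound $\chi:=|\E e^{ik\cdot y(\Gamma_{3})}|$. Choose $\zeta$ of modulus one with $\E|e^{ik\cdot y(\Gamma_{3})}-\zeta|^{2}=2(1-\chi)$. The same identity holds with $\sigma_{\beta}y$ in place of $y$, and $k\cdot y+k\cdot\sigma_{\beta}y=(k\cdot\beta)h_{3}$. By the triangle inequality,
\begin{align*}
8(1-\chi)\geq\E|e^{i(k\cdot\beta)h_{3}}-\zeta^{2}|^{2}\geq2-2|\E e^{i(k\cdot\beta)h_{3}}|\geq1.
\end{align*}
In the last step we summed a geometric series and used the assumption on $k\cdot\beta$. Since $y(\Gamma)$ is $y(\Gamma_{3})$ plus an independent vector, we get $\E[1-\cos k\cdot y(\Gamma)]\geq\frac18$.

At each of the three joining links, $\Gamma$ makes its only passage between two $\beta$-levels $j-\frac12$ and $j$. The portion of a diagram between any two such links is a $\beta$-bridge, here of height at most $K^{4}R$. So a value of $\Gamma$ that is not $R$-crowded has at most $1+B(R)\log^{2}\ell$ such links. Lemma \ref{lemma:count} therefore applies with $m\succ B(R)^{4}$ and $M\prec B(R)^{3}$. It gives
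\begin{align*}
\sum_{\alpha\text{-bridges}}w\,e^{-h/R}(1-\cos k\cdot y)\succ B(R).
\end{align*}
Because $k\cdot\sigma_{\alpha}y=-k\cdot y$, the number $\phi_{R}(k)$ is real. By \eqref{eq:renewal}, the left side above equals
\begin{align*}
\frac{\phi_{R}(0)-\phi_{R}(k)}{(1-\phi_{R}(0))(1-\phi_{R}(k))}\leq4B(R)^{2}\sum_{\mathrm{irr}}w\,(1-\cos k\cdot y).
\end{align*}
The claim follows.
\end{proof}

\begin{lemma}\label{lemma:spread}
There is a random $\alpha$-bridge $\Sigma$ of mass $\succ B(R_{2})$, with height $h\in[R_{2},2R_{2})$, which is in $\{|x|<2A_{0}R_{2}\}$ and satisfies
\begin{align*}
\max_{y}\pp\big(y(\Sigma)=y\,\big|\,h\big)\prec R_{1}^{1-d}\qquad\text{uniformly in }h.
\end{align*}
\end{lemma}
\begin{proof}
Let $n_{0}=\ell^{\kappa}B(R_{1})$ and $n_{1}=B(R_{2})\log^{2}\ell$. Call a bridge \emph{typical} if its number of irreducible factors lies in $[n_{0},n_{1}]$. The bridges with exactly $n$ factors have weight at most $1$, by Lemma \ref{lemma:renewal}. Together with Lemma \ref{lemma:cuts}, this shows that the atypical bridges of height less than $2R_{2}$ have weight at most $n_{0}+1$. By \eqref{eq:growth} and \eqref{eq:regular}, this is $\mathrm{o}(R_{2}b(2R_{2}))$.

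Let $\mu_{h}(y)$ be the weight of the typical bridges of height $h$ that end at $y$. Given $h$, the point $y$ is determined by $(y_{1}-y_{2},y_{3},\ldots,y_{d})$. We use Fourier inversion in these coordinates, so that $k=(k_{2},-k_{2},k_{3},\ldots,k_{d})$. The symmetry $\sigma_{\alpha}$ preserves heights, and we obtain
\begin{align*}
\sum_{h}\max_{y}\mu_{h}(y)\leq\sum_{n_{0}\leq n\leq n_{1}}\int_{[-\pi,\pi]^{d-1}}\Big(\sum_{\mathrm{irr}}w\,|\cos k\cdot y|\Big)^{n}dk_{2}\cdots dk_{d}.
\end{align*}
We have $|\cos s|\leq1-(1-\cos2s)/4$. So if $2k$ satisfies the assumption of Lemma \ref{lemma:fourier}, the integrand is at most $\exp(-\ell^{\kappa/2})$. If it does not, the choices $\beta=\mathbf{e}_{1}\pm\mathbf{e}_{j}$ show that each of $4k_{2},\ldots,4k_{d}$ is within $4\pi/R_{1}$ of $2\pi\Z$. This set has volume $\lesssim R_{1}^{1-d}$, and the integrand is at most $1$ on it. Hence
\begin{align*}
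\sum_{h}\max_{y}\mu_{h}(y)\lesssim n_{1}R_{1}^{1-d}.
\end{align*}

By Markov's inequality, at least half of the heights $h\in[R_{2},2R_{2})$ have two properties: the atypical bridges of height $h$ have weight at most $b(2R_{2})/4$, and $\max_{y}\mu_{h}(y)\lesssim n_{1}R_{1}^{1-d}/R_{2}$. Choose $h$ uniformly among these. Then sample $\Sigma$, in proportion to $w$, from the typical bridges of height $h$ in $\{|x|<A_{0}h\}$. These have weight at least $b(2R_{2})/4$ by Lemma \ref{lemma:confine}. Both claims now follow from \eqref{eq:regular}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Fix a link arriving at the origin from $\alpha$-level $-\frac12$. A \emph{long excursion} is a diagram that begins with this link, exits $\{\alpha\cdot x\geq0\}$, and visits a node of $\alpha$-level at least $R_{3}$. Lemma \ref{lemma:flux}(b), with $D=\{0\leq\alpha\cdot x<R_{3}\}$, gives
\begin{align}
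w\{\text{long excursions}\}\leq b(R_{3})\leq B(R_{3})/R_{3}.\label{eq:upper}
\end{align}
We will prove that
\begin{align}
w\{\text{long excursions}\}\succ\frac{B(R_{3})^{2}}{R_{3}B(R_{2})}.\label{eq:lower}
\end{align}
Together these give $B(R_{3})\prec B(R_{2})$, which contradicts \eqref{eq:growth}.

\medskip\noindent\emph{Step 1: construction.}
Consider the roots
\begin{align*}
\beta_{0}=\alpha,\qquad\beta_{1}=\mathbf{e}_{1}+\mathbf{e}_{3},\qquad\beta_{2}=\mathbf{e}_{3}-\mathbf{e}_{2},\qquad\beta_{3}=-\alpha,
\end{align*}
which satisfy $\beta_{i-1}\sim\beta_{i}$. Starting from the origin, we place the following diagrams end to end.
\begin{itemize}
\item $\Gamma_{\uparrow}$ is a standard $\alpha$-bridge whose height is uniform in $[R_{3},2R_{3})$.
\item $\Sigma$ is the bridge of Lemma \ref{lemma:spread}.
\item For $i=1,2,3$, $\Theta_{i}$ is a turn from $\beta_{i-1}$ to $\beta_{i}$ whose size is uniform in $[K^{i}R_{2},K^{i}R_{2}+R_{2})$.
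\item $\Gamma_{\downarrow}$ is a standard $(-\alpha)$-bridge whose height is such that it ends at a vertex $x_{*}$ of $\alpha$-level $0$.
\item $\Gamma_{*}$ visits only $x_{*}$, and leaves it in the direction $-\mathbf{e}_{1}$. It has weight $1/(2d)$.
\end{itemize}
The first five are independent. The bridge $\Gamma_{\downarrow}$ depends on them only through its height, which lies in $[R_{3}/2,3R_{3}]$. By \eqref{eq:mass} and \eqref{eq:regular}, this tuple satisfies the first assumption of Lemma \ref{lemma:count} with
\begin{align}
m\succ B(R_{3})\cdot B(R_{2})^{4}\cdot B(R_{3})/R_{3}.\label{eq:m}
\end{align}

\noindent\emph{Step 2: disjointness.}
Let $o_{0},\ldots,o_{4}$ be the starting vertices of $\Sigma,\Theta_{1},\Theta_{2},\Theta_{3},\Gamma_{\downarrow}$, and write $o=o_{1}$. The bridge $\Sigma$ is within distance $4A_{0}R_{2}$ of $o$. For $i=1,2,3$,
\begin{align}
\Sigma,\Theta_{1},\ldots,\Theta_{i}\text{ and }o_{i+1}\text{ are within distance }3K^{i}R_{2}\text{ of }o.\label{eq:inner}
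\end{align}
The piece following $\Theta_{i}$ lies in the half-space $\{\beta_{i}\cdot x\geq\beta_{i}\cdot o_{i+1}\}$. This half-space misses $\Theta_{i}$, and on it we have $\beta_{i}\cdot(x-o)\geq K^{i}R_{2}/2$. Therefore
\begin{align}
\text{all pieces after }\Theta_{i}\text{ are at distance at least }K^{i}R_{2}/4\text{ from }o.\label{eq:outer}
\end{align}
Also, $\Gamma_{\uparrow}$, $\Sigma$ and $\Theta_{1}$ occupy disjoint ranges of $\alpha$-levels, and only $\Gamma_{\uparrow}$ and $\Gamma_{*}$ visit $\alpha$-level $0$. So the only possible intersections are between $\Gamma_{\uparrow}$ and the last four diagrams.

Let $Z$ be the set of vertices visited by $\Theta_{2},\Theta_{3},\Gamma_{\downarrow},\Gamma_{*}$. Let $\mathcal{G}$ be the event that no vertex visited by $\Gamma_{\uparrow}$ is within distance $1$ of $Z$. A piece that visits an edge also visits one of its endpoints. Hence on $\mathcal{G}$ the seven visited sets are disjoint, and the product is a long excursion.

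We claim that $\pp(\mathcal{G})\to1$. Condition on the height of $\Sigma$ and on the shapes of all the other pieces. This fixes $Z-o$ and the $\alpha$-level of $o$. By Lemma \ref{lemma:spread}, each position of $o$ then has probability $\prec R_{1}^{1-d}$. So the conditional probability of $\mathcal{G}^{c}$ is $\prec R_{1}^{1-d}$ times the number of pairs consisting of a vertex of $\Gamma_{\uparrow}$ and a vertex of $Z$ whose $\alpha$-levels differ by at most $2$.

Given its height, $\Gamma_{\uparrow}$ is independent of the levels of $Z$. By Lemma \ref{lemma:occupy}, it visits on average $\lesssim1/b(2R_{3})\prec R_{3}/B(R_{3})$ vertices of each level. The same lemma, summed over levels, gives $\E|Z|\lesssim R_{3}/b(3R_{3})\prec R_{3}^{2}/B(R_{3})$. If $\lambda>0$, we also have $\E|Z|\prec1/\lambda$. Indeed, by Lemma \ref{lemma:flux}(c), a piece visits more than $1+\lambda^{-1}\log^{2}\ell$ edges with probability at most $\ell^{\mathrm{O}(1)}e^{-\log^{2}\ell}$, and $|Z|\leq\ell^{\mathrm{O}(1)}$ always. Altogether,
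\begin{align}
\pp(\mathcal{G}^{c})\prec R_{1}^{1-d}\,\frac{R_{3}}{B(R_{3})}\,\min\left(\frac{R_{3}^{2}}{B(R_{3})},\frac1\lambda\right).\label{eq:miss}
\end{align}
We now use \eqref{eq:large}. For $d\geq4$, the right side is at most $\ell^{3\varepsilon/10}B(R_{3})^{-2}\leq\ell^{-\varepsilon/2}$. For $d=3$, it is at most
\begin{align*}
\ell^{\varepsilon/5}\min\left(\frac{R_{3}}{B(R_{3})^{2}},\frac{1}{\lambda R_{3}B(R_{3})}\right).
\end{align*}
If $\Lambda=\ell^{1/2}$, the first entry of the minimum is at most $\ell^{-\varepsilon}$. If $\Lambda=\lambda^{-1/3}$, the geometric mean of the two entries is $(\lambda B(R_{3})^{3})^{-1/2}\leq\ell^{-3\varepsilon/4}$. In all cases $\pp(\mathcal{G}^{c})\to0$.

\medskip\noindent\emph{Step 3: counting factorizations.}
Let $\gamma$ be a value of the product on $\mathcal{G}$ that is not $R_{2}$-crowded. We show that it arises from $\prec B(R_{2})^{5}$ tuples in $\mathcal{G}$.

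Fix one path belonging to $\gamma$. By Lemma \ref{lemma:algebra}(b), every such tuple cuts this path into consecutive segments. The tuple is determined by the times $s_{0}<\cdots<s_{4}$ at which $\Sigma,\Theta_{1},\Theta_{2},\Theta_{3},\Gamma_{\downarrow}$ begin; at time $s_{i}$ the path is at $o_{i}$. The nodes of $\gamma$ of highest $\alpha$-level belong to the turns. By \eqref{eq:inner}, this locates $o$ up to a distance $3K^{3}R_{2}$. So we can divide the tuples into $\mathrm{O}(1)$ classes such that $|o-o'|\leq R_{2}/4$ for any two tuples in one class.

For two tuples in one class, with the second marked by primes, we claim that
\begin{align}
s_{i}'<s_{i+1}\qquad\text{for }i=0,1,2,3.\label{eq:interlace}
\end{align}
Up to time $s_{0}'$, the $\alpha$-level of the path is at most $\alpha\cdot o'-R_{2}<\alpha\cdot o$. This proves the case $i=0$. For $i\geq1$, \eqref{eq:inner} gives $|o_{i}'-o|\leq4K^{i-1}R_{2}<K^{i}R_{2}/4$. By \eqref{eq:outer}, the path cannot be at $o_{i}'$ from time $s_{i+1}$ on. This proves \eqref{eq:interlace}.

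Now fix $i\in\{0,\ldots,4\}$. Let $\beta=\alpha$ if $i=0$, and $\beta=\beta_{i-1}$ otherwise. Suppose that two tuples in one class have $s_{i}<s_{i}'$, and consider the segment of the path between these times. By \eqref{eq:interlace}, it is part of the piece that begins at $s_{i}$ in the first tuple, so its $\beta$-levels are at least $\beta\cdot o_{i}$. By \eqref{eq:interlace} with the tuples exchanged, it is part of the piece that ends at $s_{i}'$ in the second tuple, so its $\beta$-levels are less than $\beta\cdot o_{i}'$. The segment is therefore a $\beta$-bridge, of height at most $K^{4}R_{2}$. Moreover, at each of the two times, the sets visited by the path before and after that time are disjoint.

It follows that if $s_{i}$ takes $n+1\geq2$ values within a class, then $\gamma=\gamma_{1}\gamma_{2}\gamma_{3}$, where $\gamma_{2}$ is a bridge of height at most $K^{4}R_{2}$ with at least $n$ irreducible factors. Since $\gamma$ is not crowded, $n<B(R_{2})\log^{2}\ell$. This holds for each of the five times, which gives the claimed bound.

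We finally apply Lemma \ref{lemma:count} with $\varphi=1$, with $m$ as in \eqref{eq:m}, and with $M\prec B(R_{2})^{5}$. This proves \eqref{eq:lower}, and hence Proposition \ref{prop:key}. \qed

\section{Possible refinements}\label{section:refine}
This section is heuristic. A bridge of height $R$ visits at most about $R^{2}/B(R)$ vertices, and absorption limits this number to about $1/\lambda$. Two sets of this size, placed at random in a cube of side $R$, miss each other when
\begin{align*}
\min\big(R^{2}/B(R),1/\lambda\big)^{2}\ll R^{d}.
\end{align*}
Our argument says that $B$ cannot grow as a power under this condition. For $d\geq4$, any power growth of $B$ implies the condition. For $d=3$, it leaves room for $B(R)\approx R^{1/2}$ up to $R\approx\lambda^{-2/3}$, which is the origin of $\theta_{3}=1/3$. For $d=2$, it gives nothing.

We expect that $\theta_{3}$ can be replaced by $0$, and that the factor $t^{\varepsilon}$ can be removed. The first improvement seems to require a lower bound on the weight of two bridges that do intersect, where Lemma \ref{lemma:algebra}(b) no longer applies. The second would require control of the overcounting in Lemma \ref{lemma:count} without logarithmic losses, and of the irregular scales that Lemma \ref{lemma:scales} avoids.

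The Lorentzian law is used because it turns $H$ exactly into a finite-range network with independent uniform phases. We do not know such a representation for the Gaussian matrices of \cite{DY24}, and we do not prove Theorem \ref{theorem:main} for them.

\appendix
\section{Auxiliary bridge estimates}\label{section:aux}
The estimates below hold for every network on $\Z^{d}$ and every root $\alpha$. Recall that $A_{0}=16d^{2}$.

\begin{lemma}\label{lemma:confine}
The $\alpha$-bridges of height $h$ that are in $\{|x|<A_{0}h\}$ have weight at least $b(h)/2$.
\end{lemma}
\begin{proof}
Fix a root $\beta\neq\pm\alpha$, and set $q=8d^{2}h$. Let $p$ be the weight of the $\alpha$-bridges of height $h$ that visit a node of $\beta$-level at least $2q$. Let $F(u)$ be the weight of the $\alpha$-pieces in $\{0\leq\alpha\cdot x<h,\ \beta\cdot x<u\}$ with $\beta\cdot y=u$ and $0\leq\alpha\cdot y<h$. By Lemma \ref{lemma:flux}(b), $p\leq F(u)$ for $q<u\leq2q$.

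Fix $j\in[0,h)$. Take the pieces counted by these $F(u)$ that have $\alpha\cdot y=j$, and translate them to end at the origin. The results are distinct. They enter $D'=\{\alpha\cdot x\geq-j,\ \beta\cdot x<0\}$, and they are not in $D=D'\cap\{\beta\cdot x\geq-q\}$. A diagram that enters $D$ from $D'\setminus D$ and ends at the origin is a translate of a $\beta$-bridge of height $q$, with either first link. So by the reversed Lemma \ref{lemma:flux}(b), the translated pieces have weight at most $2b(q)$.

Summing over $j$ gives $qp\leq2hb(q)$, so $p\leq b(h)/(4d^{2})$. There are fewer than $2d^{2}$ roots. Hence the bridges on which $\beta\cdot x<2q$ for all $\beta\neq\pm\alpha$ have weight at least $b(h)/2$. Each of the vectors $\pm\mathbf{e}_{i}$ is the average of two such roots, so these bridges are in $\{|x|<2q\}$.
\end{proof}

\begin{lemma}\label{lemma:occupy}
Let $0\in D\subset\mathbb{H}:=\{\alpha\cdot x\geq0\}$ and $j\geq0$. Let $n_{j}(\gamma)$ be the number of vertices of $\alpha$-level $j$ in $V(\gamma)$. Summing over the $\alpha$-pieces that exit $D$, we have $\sum w(\gamma)n_{j}(\gamma)\leq2d+1$.
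\end{lemma}
\begin{proof}
The origin contributes at most $1$, by Lemma \ref{lemma:flux}(a). Let $x\in D$ be any other vertex of level $j$. By Lemma \ref{lemma:flux}(b) for $D\setminus\{x\}\subset D$, the pieces that exit $D$ and visit $x$ weigh no more than the pieces in $\mathbb{H}\setminus\{x\}$ that end at $x$.

Translate the latter so that they all end at one fixed vertex $x_{0}$ of level $j$. These translations preserve $\mathbb{H}$. We obtain distinct diagrams that enter $\mathbb{H}\setminus\{x_{0}\}$ and end with one of the $2d$ links into $x_{0}$. By the reversed Lemma \ref{lemma:flux}(a), their weight is at most $2d$.
\end{proof}

\begin{lemma}\label{lemma:turn}
Let $\alpha\sim\beta$ and $u\geq1$. The turns from $\beta$ to $\alpha$ of size $u$ have weight at least $b(2u+1)/(4d)$. The same holds for the reverse turns from $\alpha$ to $\beta$ of size $u$.
\end{lemma}
\begin{proof}
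Take $D=\Pi^{+}_{\beta}(u)$ and $D'=\{0\leq\beta\cdot x<2u+1\}$. By \eqref{eq:pyramid}, we have $D\subset D'$, and no $\beta$-bridge of height $2u+1$ is in $D$. By Lemma \ref{lemma:flux}(b), the diagrams with the same first link that exit $D$ into $D'$ have weight at least $b(2u+1)$. Each of them ends at a vertex of $\alpha'$-level $u$ for some $\alpha'\sim\beta$, so it is a turn from $\beta$ to $\alpha'$. The $4(d-2)$ choices of $\alpha'$ give equal weights by symmetry. This proves the first claim.

For the second claim, take $D=\Pi^{-}_{\beta}(u)$ and $D'=\{-2u-1\leq\beta\cdot x<0\}$. We use the reversed Lemma \ref{lemma:flux}(b) for the two links that reach the origin from $\beta$-level $-\frac12$. The translates of $\beta$-bridges of height $2u+1$ that end at the origin have weight $2b(2u+1)$, when both first links are counted, and they are not in $D$. So the diagrams that enter $D$ from $D'\setminus D$ and end at the origin have at least this weight. Each of them enters $D$ at a vertex of $\alpha'$-level $-u$, from below, for some $\alpha'\sim\beta$. It is thus a translate of a reverse turn from $\alpha'$ to $\beta$. We divide by $2$ to identify the first links, and conclude by symmetry as before.
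\end{proof}

\begin{lemma}\label{lemma:cuts}
For integers $R,n\geq1$, the $\alpha$-bridges of height at most $R$ with at least $n$ irreducible factors have weight at most $2eB(R)\exp(-n/(2B(R)))$.
\end{lemma}
\begin{proof}
Their weight is at most $e\sum_{j\geq n}\phi_{R}(0)^{j}$, and $1-\phi_{R}(0)\geq1/(2B(R))$ by \eqref{eq:renewal}.
\end{proof}

\end{document}
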